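\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts,a4}

\newtheorem{teoIntro}{Theorem}
\newtheorem{coroIntro}[teoIntro]{Corollary}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{remark}[teo]{Remark}
\numberwithin{equation}{section}

\newcommand{\mc}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Bb}{\mathcal{B}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Mm}{\mathcal{M}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Rr}{\mathcal{R}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\Tt}{\mathcal{T}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\gr}{gr}
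\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\supp}{supp}

\title[Moore--Tachikawa varieties]{Finite generation and singularities of \\ Moore--Tachikawa varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Moore--Tachikawa algebra of a sphere with $n$ holes is finitely generated for every simply connected complex semisimple group, and we give explicit generators. The topological field theory of Ginzburg and Kazhdan therefore takes its values in schemes of finite type, as the Moore--Tachikawa conjecture requires. This was known in type $A$. We also prove that the varieties attached to spheres with holes are factorial and have terminal symplectic singularities. The proofs use a filtration by highest weights, whose leading terms we lift by means of shift of argument algebras.
\end{abstract}

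\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context}
We begin with the problem and its history. The statements and an outline of the arguments follow in \S\ref{summary}.

Let $G$ be a simply connected complex semisimple group, $\g$ its Lie algebra and $\Ss\subset\g$ a Kostant slice. Moore and Tachikawa \cite{MT} conjectured that there is a two-dimensional topological quantum field theory (TQFT) with values in possibly singular complex symplectic varieties. To a surface with $n$ boundary circles it should attach a variety with a Hamiltonian action of $G^n$. The disk should go to $G\times\Ss$, and gluing should go to Hamiltonian reduction. These varieties are the Higgs branches of the theories of class $S$. The whole problem lies in the pair of pants, for which one expects $\mc^2\otimes\mc^2\otimes\mc^2$ when $G=SL_2$, and the minimal nilpotent orbit closure of $E_6$ when $G=SL_3$.

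Ginzburg and Kazhdan \cite{GK} attached to the sphere with $n$ holes an affine Poisson \emph{scheme} $\Mm_n=\Spec\Aa_n$, and showed that these schemes obey the gluing law. Proofs are available in the work of Braverman--Finkelberg--Nakajima \cite[\S5]{BFN2} and of Crooks--Mayrand \cite{CM}; see also \cite{Bi}. There remained the question whether $\Mm_n$ is a variety, that is, whether $\Aa_n$ is finitely generated. This is a case of Hilbert's fourteenth problem, since $\Aa_n$ is a ring of invariants for a non-reductive group scheme.

For $n\leq2$ the answer is elementary. In type $A$, the scheme $\Mm_n$ is the Coulomb branch of a star-shaped quiver \cite{BFN2}, so it is of finite type \cite{BFN1} and has symplectic singularities \cite{Bel}. As far as we know, both properties were open for $n\geq3$ in the other types, where no such quiver is available.

Our first main result is that $\Aa_n$ is finitely generated in all types. It is generated by the moment maps and by one irreducible representation of $G^n$ for each fundamental weight. In type $A$ these are the generators described in the physics literature, see \cite{MTYY}. Our second main result is that $\Mm_n$ is factorial and has terminal symplectic singularities.

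The strategy comes from the work of Baseilhac, Faitg and Roche \cite{BFR} on another family of algebras attached to surfaces, the quantum moduli algebras. They filter a tensor power of the quantum coordinate ring of $G$ by the highest weights of its Peter--Weyl decomposition. They obtain finiteness for the associated graded algebra, pass to invariants with a Hilbert--Nagata theorem, and then return to the filtered algebra. Related filtrations are used in \cite{Gr} and \cite[\S6]{BFN1}. In our situation the filtration has an additional effect: on leading terms, the non-reductive group scheme acts through a torus.

\subsection{Summary of results}\label{summary}
For $x\in\Ss$ let $J_x\subset G$ be the centralizer of $x$. It is a commutative group. The \emph{Moore--Tachikawa algebra} $\Aa_n$, $n\geq1$, consists of the regular functions $F$ on $G^n\times\Ss$ such that
\begin{equation}\label{invariance}
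F(g_1j_1,\ldots,g_nj_n,x)=F(g_1,\ldots,g_n,x)\quad\text{if } j_i\in J_x\text{ and } j_1\cdots j_n=1.
\end{equation}
It contains the coordinates of the moment maps $\mu_i=\Ad_{g_i}x\in\g$. Let $\varpi_1,\ldots,\varpi_r$ be the fundamental weights, and $V_\lambda$ the irreducible $G$-module of highest weight $\lambda$. In \S\ref{sectionLifts} we construct $G^n$-equivariant linear maps $\Phi_\lambda:(V_\lambda^*)^{\otimes n}\to\Aa_n$.

\begin{teoIntro}[Theorems \ref{thmFinGen} and \ref{thmGenerators}]\label{intro1}
1. The algebra $\Aa_n$ is finitely generated.
\\2. It is generated by the coordinates of $\mu_1,\ldots,\mu_n$ and the images of $\Phi_{\varpi_1},\ldots,\Phi_{\varpi_r}$.
\end{teoIntro}

Here is how the proof goes. When $x$ is semisimple, $J_x$ is a maximal torus, so every element of $\Aa_n$ is a sum of weight components. We filter $\Aa_n$ by the size of the weights which occur. The components have poles where $x$ ceases to be semisimple, and in \S\ref{sectionLeading} we bound these poles for the top components. This embeds $\gr\Aa_n$ in a ring of sections of line bundles on a fiber power of the Grothendieck--Springer resolution.

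A subalgebra of a finitely generated algebra need not be finitely generated, so we must show that enough sections are leading terms. In \cite{BFR} the corresponding step is provided by the Reynolds operator, and there is none here. We use instead a theorem of Feigin, Frenkel and Rybnikov \cite{FFR}. It yields a commutative product on $V_\lambda^*$, depending on $x\in\Ss$, which is bilinear over $J_x$. These are the \emph{big algebras} of Hausel \cite{Ha}. The map $\Phi_\lambda$ is obtained by multiplying $n$ vectors in this algebra.

\begin{teoIntro}[Theorem \ref{thmSympl}, Propositions \ref{propUFD} and \ref{propCone}]\label{intro2}
1. The variety $\Mm_n$ has symplectic singularities, and its singular locus has codimension at least $4$. In particular it is Gorenstein and terminal, and it has finitely many symplectic leaves.
\\2. The algebra $\Aa_n$ is a unique factorization domain.
\\3. For $n\geq3$ the algebra $\Aa_n$ is positively graded, with symplectic form of weight $2$.
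\end{teoIntro}

The first item is proved by induction on $n$. Where one of the moment maps is regular, $\Mm_n$ has the same singularities as $\Mm_{n-1}$. The filtration shows that the remaining locus has codimension at least $n+1$. We conclude with Flenner's extension theorem, as Jia \cite{Ji} and Gannon \cite{Ga} did for the affine closure of $T^*(G/U)$.

Together with the known gluing law, these theorems give the conjecture of Moore and Tachikawa in the following form.

\begin{coroIntro}[Corollary \ref{corTQFT}]
For every $G$, the TQFT of Ginzburg and Kazhdan takes its values in affine schemes of finite type. Its values on spheres with holes are symplectic varieties.
\end{coroIntro}

In positive genus we prove finite type only, and we make no claim about reducedness or singularities. Arakawa \cite{Ar} identified $\Mm_n$ with the associated variety of the genus zero chiral algebra of class $S$. So Theorem \ref{intro2} also shows that these associated varieties have finitely many symplectic leaves in all types.

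Finally, in \S\ref{sectionMult} we treat reductive groups, and the multiplicative analogue of $\Aa_n$ in which $\Ss$ is replaced by a Steinberg slice of $G$.

\section{Preliminaries}

\subsection{Semisimple groups}
Until \S\ref{sectionMult}, $G$ is simply connected and semisimple of rank $r$. We identify $\g$ with $\g^*$ by the Killing form. Fix a maximal torus $T$ and a Borel subgroup $B=TU$, with opposite $B^-=TU^-$. Their Lie algebras are written with gothic letters. Let $W$ be the Weyl group, $P$ the weight lattice and $P_+$ the set of dominant weights. Let $h:\mc^\times\to T$ be the cocharacter $2\rho^\vee$. For $\nu\in P$ and $\lambda\in P_+$ put
\[
|\nu|=\langle\nu,2\rho^\vee\rangle,\qquad \delta_\lambda(t)=\prod_{\alpha>0}\alpha(t)^{\langle\lambda,\alpha^\vee\rangle}\quad(t\in\ft).
\]
Thus $|\alpha|>0$ for every positive root $\alpha$. The polynomial $\delta_\lambda$ has degree $|\lambda|$, it is invariant under the stabilizer $W_\lambda$ of $\lambda$, and $\delta_\lambda\delta_{\lambda'}=\delta_{\lambda+\lambda'}$.

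Let $v_\lambda$ and $v_\lambda^-$ be highest and lowest weight vectors of $V_\lambda$. Let $\xi_\lambda\in V_\lambda^*$ be the lowest weight vector with $\langle\xi_\lambda,v_\lambda\rangle=1$. The Peter--Weyl decomposition is $\mc[G]=\bigoplus_\lambda C(\lambda)$, where $C(\lambda)$ is spanned by the matrix coefficients of $V_\lambda$. The ring $\mc[G]$ is factorial and its units are constant.

\subsection{Regular centralizers}\label{sectionKostant}
Let $(e,2\rho^\vee,f)$ be a principal $\mathfrak{sl}_2$-triple with $e\in\fu$, and put $\Ss=e+\g^f$. Let $\g_\reg$ be the set of elements whose centralizer has dimension $r$. Its complement has codimension $3$. We use the following classical facts \cite{Ko1,Ko2}, \cite[\S2]{Ng}.
\begin{enumerate}
\item[(K1)] The slice $\Ss$ lies in $\g_\reg$ and maps isomorphically onto $\g\git G=\ft/W$. The adjoint action gives an isomorphism $U^-\times\Ss\to e+\fb^-$.
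\item[(K2)] The groups $J_x$ form a smooth commutative affine group scheme $J$ over $\Ss$. The map $G\times\Ss\to\g_\reg$, $(g,x)\mapsto\Ad_gx$, is a $J$-torsor. In particular it is smooth and surjective.
\item[(K3)] For $t\in\ft$, the regular elements of $t+\fu$ form one $B$-orbit, which contains $e+t$.
\item[(K4)] The action $s\cdot x=s^2\Ad_{h(s)^{-1}}x$ of $\mc^\times$ preserves $\Ss$ and contracts it to $e$.
\end{enumerate}
By (K1) there are morphisms $x:\ft\to\Ss$ and $u:\ft\to U^-$ such that
\[ x(t)=\Ad_{u(t)}(e+t),\]
and $x$ is the quotient map by $W$. For $t\in\ft_\reg$ let $a(t)$ be the element of $U$ such that $\Ad_{a(t)}t=e+t$. We get an isomorphism
\[
\iota_t:J_{x(t)}\to T,\qquad j\mapsto (u(t)a(t))^{-1}\,j\,u(t)a(t).
\]
It is a conjugation which sends $x(t)$ to $t$, so $\iota_{wt}=w\circ\iota_t$ for $w\in W$. Since $J$ is smooth over $\Ss$, identities such as \eqref{invariance} can be tested on semisimple $x$.

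Let $\theta_0$ be the automorphism of $G$ which fixes the principal triple and acts on $\ft$ by $-w_0$. Put $\theta=\Ad_{h(\sqrt{-1})}\circ\,\theta_0$. The map $-\theta$ preserves $\Ss$ and induces the identity on $\g\git G$, so it fixes $\Ss$ pointwise. If $x\in\Ss$ is semisimple, then $-\theta$ acts on $\g^x$ as an element of the Weyl group fixing $x$, hence trivially. Therefore
\begin{equation}\label{theta}
\theta(j)=j^{-1}\qquad\text{for all }x\in\Ss,\ j\in J_x.
\end{equation}

\subsection{Filtrations of algebras}
Let $A=\bigcup_{d\geq0}\Ff_d$ be a filtered commutative algebra, with $\Ff_{-1}=0$.

\begin{lem}\label{lemmaFiltration}
1. If some homogeneous elements generate $\gr A$, then any lifts of them generate $A$.
\\2. If $\gr A$ is finitely generated and $I\subset\Ff_0$, then $\dim A/IA\leq\dim\gr A/I\gr A$.
\end{lem}
\begin{proof}
1. This follows by induction on the degree.
\\2. Let $A'$ be a quotient of $A/IA$ which is a domain of the same dimension, with the quotient filtration. Then $\gr A'$ is a quotient of $\gr A/I\gr A$. The Rees algebra of $A'$ is a finitely generated domain of dimension $\dim A'+1$, and $\gr A'$ is its quotient by a non-zero element which is not a unit. Hence $\dim\gr A'=\dim A'$.
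\end{proof}

We will also use the classical Hilbert--Nagata theorem: if a reductive group acts rationally on a finitely generated commutative algebra, the subalgebra of invariants is finitely generated.

\subsection{Symplectic singularities}\label{sectionSymplSing}
A normal variety has \emph{symplectic singularities} if its smooth locus carries a symplectic form which extends to a regular $2$-form on a resolution \cite{Be}. By Flenner's theorem \cite{Fl}, the extension exists whenever the singular locus has codimension at least $4$. Symplectic singularities are rational and Gorenstein, and they are preserved by quotients by finite groups of symplectic automorphisms \cite[Prop. 1.3 and 2.4]{Be}. They have finitely many symplectic leaves \cite{Ka}. They are terminal if the singular locus has codimension at least $4$ \cite{Na}.

\subsection{Shift of argument algebras}
We regard the elements of $(\mc[\g]\otimes U(\g))^G$ as equivariant polynomial maps $\g\to U(\g)$. The first part of the next statement is the construction of the quantum shift of argument algebras \cite{Ry,FFT}, with the argument left as a variable. The second part is the cyclicity theorem of \cite{FFR}. The semisimple case follows from the simple case by tensor products.

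\begin{teo}[\cite{Ry,FFT,FFR}]\label{thmFFR}
There is a commutative subalgebra $\Bb\subset(\mc[\g]\otimes U(\g))^G$, spanned by homogeneous polynomial maps, such that the algebra $\{b(e)\,|\,b\in\Bb\}$ has a cyclic vector in every finite-dimensional irreducible $\g$-module.
\end{teo}

We may and will assume that $\Bb$ contains $\mc[\g]^G$. Fix $\lambda\in P_+$, and let $\Bb_x\subset\End(V_\lambda^*)$ be the algebra of the operators $b(x)$. The following consequence is essentially in \cite{Ha}.

\begin{lem}\label{lemmaBeta}
1. For $x\in\Ss$ and $\xi\in V_\lambda^*$ there is a unique $\beta_x(\xi)\in\Bb_x$ such that $\beta_x(\xi)\xi_\lambda=\xi$. For fixed $\xi$, the map $x\mapsto\beta_x(\xi)$ is the restriction to $\Ss$ of an element of $\Bb$.
\\2. Every $j\in J_x$ acts on $V_\lambda^*$ by an element of $\Bb_x$, and $\beta_x(j\xi)=j\,\beta_x(\xi)$.
\end{lem}
\begin{proof}
1. If $b\in\Bb$ is homogeneous of degree $k$, then
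\begin{equation}\label{homogeneity}
b(s\cdot x)=s^{2k}\,h(s)^{-1}\,b(x)\,h(s).
\end{equation}
Taking $x=e$, we see that $b(e)$ raises the $h$-weights by $2k$. If $k=0$ it is a scalar, by Schur's lemma. So $\Bb_e$ is a local algebra whose maximal ideal $\mathfrak{m}$ raises weights, and $\xi_\lambda\notin\mathfrak{m}V_\lambda^*$. By Theorem \ref{thmFFR} the space $V_\lambda^*/\mathfrak{m}V_\lambda^*$ has dimension one. Hence $\xi_\lambda$ is cyclic for $\Bb_e$, by Nakayama's lemma.

Choose homogeneous $b_1,\ldots,b_N\in\Bb$ such that the vectors $b_i(e)\xi_\lambda$ form a basis. By \eqref{homogeneity}, the determinant of the vectors $b_i(x)\xi_\lambda$ is an eigenfunction for the action (K4). It does not vanish at $e$, so it is a non-zero constant on $\Ss$. Thus $\xi=\sum_ip_i(x)b_i(x)\xi_\lambda$ with $p_i\in\mc[\Ss]=\mc[\g]^G$, and we put $\beta_x(\xi)=\sum_ip_i(x)b_i(x)$. An operator which commutes with $\Bb_x$ is determined by its value on the cyclic vector $\xi_\lambda$. This gives uniqueness.

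2. By equivariance $j$ commutes with $\Bb_x$. So the last remark gives $j=\beta_x(j\xi_\lambda)$ and $\beta_x(j\xi)=j\beta_x(\xi)$.
\end{proof}

\section{The Moore--Tachikawa algebra $\Aa_n$}

\subsection{Definition of $\Aa_n$ and $\Mm_n$}\label{sectionDef}
By (K2), the map
\[\mu=(\mu_1,\ldots,\mu_n):G^n\times\Ss\to\g_\reg^n\]
is a $J^n$-torsor over the smooth closed subvariety formed by the tuples of conjugate elements. Let $\Mm_n^\circ$ be the $J$-torsor induced by the multiplication $J^n\to J$. It is the quotient of $G^n\times\Ss$ by the kernel of this multiplication. It is smooth and irreducible, and
\begin{equation}\label{dimension}
\dim\Mm_n^\circ=n\dim G-(n-2)r.
\end{equation}
The $2$-form $\sum_id\langle x,g_i^{-1}dg_i\rangle$ descends to a symplectic form $\omega$ on $\Mm_n^\circ$. The action of $G^n$ by left translations is Hamiltonian, with moment map $\mu$ for the appropriate sign convention \cite{GK,Bi,CM}.

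\begin{defi}
We put $\Aa_n=\mc[\Mm_n^\circ]$ and $\Mm_n=\Spec\Aa_n$.
\end{defi}

This agrees with \eqref{invariance}. The ring $\Aa_n$ is a normal domain. We view it as an algebra over $\mc[\g^n]$ by means of $\mu$. Since $\Mm_n^\circ\to\g_\reg^n$ is an affine morphism, $\Mm_n^\circ$ is the open subset $\mu^{-1}(\g_\reg^n)$ of $\Mm_n$. The following facts are well known, and we recall their proofs.

\begin{lem}\label{lemmaInduction}
1. We have $\Mm_1=G\times\Ss$ and $\Mm_2\cong G\times\g$.
\\2. For $n\geq2$ and each $i$ there is a smooth surjective morphism from $G\times\Mm_{n-1}$ to the open subset $\mu_i^{-1}(\g_\reg)$ of $\Mm_n$.
\end{lem}
\begin{proof}
1. The first equality is clear. By \eqref{theta} and (K2), the map $(g_1,g_2,x)\mapsto(g_1\theta(g_2)^{-1},\Ad_{g_1}x)$ identifies $\Mm_2^\circ$ with $G\times\g_\reg$. The complement of this set in $G\times\g$ has codimension $3$.

2. Take $i=n$, and pull $\mu_n$ back along the smooth map $G\times\Ss\to\g$, whose image is $\g_\reg$. A point of $\Mm_n^\circ\times_\g(G\times\Ss)$ lying over $(g,x)$ has a representative with $g_n=g$. It is unique up to the equivalence relation which defines $\Mm_{n-1}^\circ$. So this fiber product is $G\times\Mm_{n-1}^\circ$. Global functions commute with flat base change, hence $\Mm_n\times_\g(G\times\Ss)=G\times\Mm_{n-1}$.
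\end{proof}

\subsection{The filtration by highest weights}\label{sectionFiltration}
Write $g=(g_1,\ldots,g_n)$. The isomorphisms $\iota_t$ define an action of $T^n$ on the affine variety $G^n\times\ft_\reg$, by right translations. We say that a function $\phi$ on it \emph{has weight} $\nu\in P$ if
\[
\phi(g_1j_1,\ldots,g_nj_n,t)=\nu\bigl(\iota_t(j_1\cdots j_n)\bigr)\,\phi(g,t)\qquad(j_i\in J_{x(t)}).
\]
By \eqref{invariance}, every $F\in\Aa_n$ has a unique finite decomposition
\[
F(g,x(t))=\sum_{\nu\in P}F_\nu(g,t),
\]
where $F_\nu\in\mc[G^n\times\ft_\reg]$ has weight $\nu$. Since $x(wt)=x(t)$ and $\iota_{wt}=w\circ\iota_t$, we have
\begin{equation}\label{symmetry}
F_{w\nu}(g,wt)=F_\nu(g,t)\qquad(w\in W).
\end{equation}
In particular the set $\supp F=\{\nu\,|\,F_\nu\neq0\}$ is stable under $W$.

\begin{defi}
We denote by $\Ff_d$ the space of the $F\in\Aa_n$ such that $|\nu|\leq d$ for all $\nu\in\supp F$.
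\end{defi}

Weights add under multiplication, so $(\Ff_d)$ is a filtration of the algebra $\Aa_n$. The space $\Ff_0$ contains the image of $\mc[\g^n]$. By \eqref{symmetry} we have $\Ff_{-1}=0$. Moreover, if $F\in\Ff_d$, then every $\nu\in\supp F$ with $|\nu|=d$ is dominant, since otherwise a simple reflection would increase $|\nu|$.

If $F\in\Aa_n$ lies in $C(\lambda)$ as a function of $g_1$, then $\supp F$ consists of weights of $V_\lambda$, so $F\in\Ff_{|\lambda|}$. Remark \ref{remarkPW} will show that such elements generate the filtration over $\mc[\g^n]$.

\subsection{Leading terms}\label{sectionLeading}
Let $\fb_n\subset\fb^n$ be the space of the tuples $y=(y_1,\ldots,y_n)$ whose entries have the same image in $\ft=\fb/\fu$. Put
\[ X=G^n\times^{B^n}\fb_n.\]
This is the $n$-th fiber power over $\ft$ of the Grothendieck--Springer resolution. It is a vector bundle over $(G/B)^n$, of total dimension $n(\dim G-r)+r$. It has a smooth map to $\ft$, and a projective map to $\g^n$ given by $[g,y]\mapsto(\Ad_{g_i}y_i)_i$.

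For $\lambda\in P_+$ let $\Oo(\lambda)$ be the line bundle on $G/B$ whose space of sections is $V_\lambda^*$. Let $L_\lambda$ be the pull-back of $\Oo(\lambda)^{\boxtimes n}$ to $X$, and put $\Gamma_\lambda=H^0(X,L_\lambda)$. Explicitly, $\Gamma_\lambda$ consists of the regular functions on $G^n\times\fb_n$ such that
\[\phi(gb,\Ad_b^{-1}y)=\lambda(b_1)\cdots\lambda(b_n)\,\phi(g,y)\qquad(b\in B^n).\]

\begin{lem}\label{lemmaSections}
The substitution $\phi\mapsto\phi\bigl(g_1u(t),\ldots,g_nu(t),e+t,\ldots,e+t\bigr)$ identifies $\Gamma_\lambda$ with the space of regular functions on $G^n\times\ft$ whose restriction to $G^n\times\ft_\reg$ has weight $\lambda$.
\end{lem}
\begin{proof}
Over $\ft_\reg$ the variety $X$ is $(G/T)^n\times\ft_\reg$, and the substitution is equal to $\phi\bigl((g_iu(t)a(t))_i,t,\ldots,t\bigr)$. So it identifies the sections of $L_\lambda$ over this open set with the functions of weight $\lambda$ on $G^n\times\ft_\reg$. Clearly a global section gives a function which is regular on $G^n\times\ft$.

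Conversely, the complement of this open set is the union of the irreducible divisors $\{\alpha(t)=0\}$ of the smooth variety $X$. By (K3), the image of the map $G^n\times\ft\to X$ used in the substitution is the set where all the $y_i$ are regular. This set contains a dense open subset of each of these divisors. Hence a section with a pole along one of them cannot give a regular function.
\end{proof}

From now on we regard
\[\widetilde{\Aa}=\bigoplus_{\lambda\in P_+}\Gamma_\lambda\]
as a subalgebra of $\mc[G^n\times\ft]$, graded by $|\lambda|$. The two maps from $\mc[\g^n]$, given by $\mu$ and by $X\to\g^n$, agree.

\begin{prop}\label{propLeading}
Let $F\in\Ff_d$, and let $\lambda\in P_+$ satisfy $|\lambda|=d$. Then $\delta_\lambda F_\lambda$ belongs to $\Gamma_\lambda$, and it is invariant under the action of $W_\lambda$ on the variable $t$. The maps
\[\sigma_d(F)=\sum_{\lambda\in P_+,\ |\lambda|=d}\delta_\lambda F_\lambda\]
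define an injective morphism of graded $\mc[\g^n]$-algebras $\gr\Aa_n\to\widetilde{\Aa}$.
\end{prop}
\begin{proof}
The center of $G$ acts on $\Aa_n$ by translating $g_1$. Replacing $F$ by an isotypic component, we may assume that $\supp F$ lies in the coset of $\lambda$ modulo the root lattice.

Let $\partial$ be the derivative at $s=0$ along $g_1\mapsto g_1\exp(s\,x(t))$. It preserves $\mc[G^n\times\ft]$, and $\partial F_\nu=\nu(t)F_\nu$. Taking products over $\nu\in\supp F\setminus\{\lambda\}$, we get
\[
\prod_\nu\bigl(\partial-\nu(t)\bigr)\,F(g,x(t))=\prod_\nu(\lambda-\nu)(t)\;F_\lambda(g,t).
\]
The left-hand side is regular on $G^n\times\ft$. Let $\alpha$ be a positive root. It follows that the order of the pole of $F_\lambda$ along $\alpha=0$ is at most the number of those $\nu$ for which $\lambda-\nu$ is proportional to $\alpha$.

Roots are primitive in the root lattice, so such a weight is $\nu=\lambda-k\alpha$ with $k$ a non-zero integer. Put $m=\langle\lambda,\alpha^\vee\rangle$. The inequality $|\nu|\leq|\lambda|$ gives $k>0$. The weight $s_\alpha\nu=\lambda-(m-k)\alpha$ also lies in $\supp F$, so $k\leq m$. Thus the pole has order at most $m$. As $F_\lambda$ has no poles outside the root hyperplanes, $\delta_\lambda F_\lambda$ is regular. It lies in $\Gamma_\lambda$ by Lemma \ref{lemmaSections}, and it is $W_\lambda$-invariant by \eqref{symmetry}.

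The weights $\nu\in\supp F$ with $|\nu|=d$ are dominant, so the kernel of $\sigma_d$ is $\Ff_{d-1}$. Multiplicativity follows from the additivity of weights and from $\delta_\lambda\delta_{\lambda'}=\delta_{\lambda+\lambda'}$.
\end{proof}

We identify $\gr\Aa_n$ with its image in $\widetilde{\Aa}$.

\section{Finite generation of $\Aa_n$}
Put $v_\lambda(t)=u(t)v_\lambda$. The sections of $L_\lambda$ which come from $(G/B)^n$ form the subspace $E_\lambda\subset\Gamma_\lambda$ spanned by the functions
\[\prod_{i=1}^n\langle\xi_i,g_iv_\lambda(t)\rangle,\qquad\xi_i\in V_\lambda^*.\]
They generate the line bundle $L_\lambda$, and $E_\lambda E_{\lambda'}=E_{\lambda+\lambda'}$. Let
\[\Rr=\bigoplus_{\lambda\in P_+}\Rr_\lambda,\qquad\Rr_\lambda=\mc[\g^n]\,E_\lambda.\]
This is the subalgebra of $\widetilde{\Aa}$ generated by $\mc[\g^n]$ and $E_{\varpi_1},\ldots,E_{\varpi_r}$. We will show successively that:
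\begin{enumerate}
\item $\Rr$ is contained in $\gr\Aa_n$;
\item $\widetilde{\Aa}$ is a finite $\Rr$-module, which already gives finite generation;
\item $\gr\Aa_n$ is equal to $\Rr$.
\end{enumerate}

\subsection{Lifting the sections}\label{sectionLifts}
\begin{defi}
For $\xi_1,\ldots,\xi_n\in V_\lambda^*$, let $\Phi_\lambda(\xi_1\otimes\cdots\otimes\xi_n)$ be the function
\[
(g,x)\longmapsto\bigl\langle\beta_x(g_1^{-1}\xi_1)\cdots\beta_x(g_n^{-1}\xi_n)\,\xi_\lambda,\ v_\lambda^-\bigr\rangle
\]
on $G^n\times\Ss$.
\end{defi}

By Lemma \ref{lemmaBeta} this function is regular. By the same lemma, replacing each $g_i$ by $g_ij_i$ multiplies the product of the operators $\beta_x$ by $(j_1\cdots j_n)^{-1}$. So the function belongs to $\Aa_n$. It lies in $C(\lambda)$ in each variable $g_i$, hence in $\Ff_{|\lambda|}$.

For $t\in\ft_\reg$, the vector $v_\lambda(t)=u(t)a(t)v_\lambda$ spans a weight space of $J_{x(t)}$ in $V_\lambda$. This line is preserved by the transposes of the operators in $\Bb_{x(t)}$. So there is a scalar $\chi(b)(t)$ such that
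\begin{equation}\label{character}
\langle b(x(t))\,\xi,v_\lambda(t)\rangle=\chi(b)(t)\,\langle\xi,v_\lambda(t)\rangle\qquad(b\in\Bb,\ \xi\in V_\lambda^*).
\end{equation}
Taking $\xi=\xi_\lambda$ and using $\langle\xi_\lambda,v_\lambda(t)\rangle=1$, we see that $\chi$ is a morphism of algebras $\Bb\to\mc[\ft]$, and that
\begin{equation}\label{characterBeta}
\chi\bigl(\beta(\xi)\bigr)(t)=\langle\xi,v_\lambda(t)\rangle.
\end{equation}

\begin{prop}\label{propLift}
There is a constant $c_\lambda\neq0$ such that
\[
\sigma_{|\lambda|}\bigl(\Phi_\lambda(\xi_1\otimes\cdots\otimes\xi_n)\bigr)=c_\lambda\prod_{i=1}^n\langle\xi_i,g_iv_\lambda(t)\rangle.
\]
In particular $\Rr\subset\gr\Aa_n$.
\end{prop}
\begin{proof}
Let $F=\Phi_\lambda(\xi_1\otimes\cdots\otimes\xi_n)$. The only weight $\nu$ of $V_\lambda$ with $|\nu|=|\lambda|$ is $\lambda$, so $\sigma_{|\lambda|}(F)=\delta_\lambda F_\lambda$. Let $t\in\ft_\reg$ and $x=x(t)$, and put
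\[\zeta=\beta_x(g_1^{-1}\xi_1)\cdots\beta_x(g_n^{-1}\xi_n)\,\xi_\lambda.\]
Translating $g_1$ by $j\in J_x$ changes $F$ into $\langle j^{-1}\zeta,v_\lambda^-\rangle$. So $F_\lambda$ is obtained by replacing $\zeta$ with its component in the line on which $j^{-1}$ acts by $\lambda(\iota_t(j))$. This component is $\langle\zeta,v_\lambda(t)\rangle\,u(t)a(t)\xi_\lambda$. Now use \eqref{character}, \eqref{characterBeta} and the $U^-$-invariance of $v_\lambda^-$. We obtain
\[
F_\lambda=\psi(t)\prod_{i=1}^n\langle\xi_i,g_iv_\lambda(t)\rangle,\qquad\text{where }\psi(t)=\langle a(t)\xi_\lambda,v_\lambda^-\rangle.
\]
It remains to show that $\delta_\lambda\psi$ is a non-zero constant.

Taking $g_i=1$ and $\xi_i=\xi_\lambda$, Proposition \ref{propLeading} shows that $\delta_\lambda\psi$ is a polynomial. We have $a(s^2t)=h(s)^{-1}a(t)h(s)$, and $h(s)$ acts on both $\xi_\lambda$ and $v_\lambda^-$ by $s^{-|\lambda|}$. Hence $\psi$ is homogeneous of degree $-|\lambda|$, and $\delta_\lambda\psi$ is constant.

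For $t=\rho^\vee$ we have $a(t)=\exp(-e)$. So $\psi(\rho^\vee)$ is a non-zero multiple of $\langle e^{|\lambda|}\xi_\lambda,v_\lambda^-\rangle$. By the representation theory of $\mathfrak{sl}_2$, the operator $e^{|\lambda|}$ maps the $h$-weight space of weight $-|\lambda|$ in $V_\lambda^*$ isomorphically onto the one of weight $|\lambda|$. These are the lowest and highest weight lines. Thus $\psi(\rho^\vee)\neq0$.
\end{proof}

\subsection{Finiteness of $\Aa_n$}
Let $\Tt$ be the total space of the vector bundle $L_{\varpi_1}^{-1}\oplus\cdots\oplus L_{\varpi_r}^{-1}$ over $X$. Then $\mc[\Tt]=\widetilde{\Aa}$, and by \eqref{dimension} we have
\begin{equation}\label{dimT}
\dim\Tt=\dim X+r=\dim\Mm_n^\circ.
\end{equation}

\begin{teo}\label{thmFinGen}
The algebras $\gr\Aa_n$ and $\Aa_n$ are finitely generated. The natural morphism $\Tt\to\Spec\gr\Aa_n$ is surjective.
\end{teo}
\begin{proof}
Since $E_{\varpi_i}$ generates $L_{\varpi_i}$, the variety $\Tt$ is closed in $X\times\prod_iE_{\varpi_i}^*$. Since $X\to\g^n$ is projective, the morphism
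\[\Tt\to\g^n\times\prod_iE_{\varpi_i}^*\]
is proper. The direct image of $\Oo_\Tt$ is therefore coherent, which means that $\widetilde{\Aa}$ is a finite module over the Noetherian ring $\Rr$. By Propositions \ref{propLeading} and \ref{propLift} we have $\Rr\subset\gr\Aa_n\subset\widetilde{\Aa}$. So $\gr\Aa_n$ is a finite $\Rr$-module, hence a finitely generated algebra. By Lemma \ref{lemmaFiltration}, $\Aa_n$ is finitely generated.

The proper morphism above factors through $\Spec\gr\Aa_n$. Thus $\Tt\to\Spec\gr\Aa_n$ is proper. It is also dominant, so it is surjective.
\end{proof}

\subsection{Generators of $\Aa_n$}
This subsection is not used in the rest of the paper, except for Proposition \ref{propCone}. We need two results of Broer \cite[Th. 2.4 and Prop. 2.6]{Br}. For $\lambda\in P_+$, the pull-back of $\Oo(\lambda)$ to $T^*(G/B)$ has no higher cohomology, and its space of sections is generated by $V_\lambda^*$ as a $\mc[\g]$-module.

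\begin{lem}\label{lemmaBroer}
We have $\Gamma_\lambda=\mc[\ft]\,\Rr_\lambda$.
\end{lem}
\begin{proof}
The map $X\to\ft$ is flat, and its fiber over $0$ is $X_0=T^*(G/B)^n$. By Broer's results and the K\"unneth formula, $L_\lambda$ has no higher cohomology on $X_0$, and $H^0(X_0,L_\lambda)$ is generated over $\mc[\g^n]$ by $E_\lambda$. The $\mc[\ft]$-modules $H^i(X,L_\lambda)$ are non-negatively graded by the scaling of $y$. By base change and the graded Nakayama lemma, they vanish for $i>0$ and $\Gamma_\lambda\otimes_{\mc[\ft]}\mc=H^0(X_0,L_\lambda)$. A second application of the graded Nakayama lemma gives the result.
\end{proof}

\begin{lem}\label{lemmaInvariantsStable}
The space $\Rr_\lambda$ is stable under multiplication by $\mc[\ft]^{W_\lambda}$.
\end{lem}
\begin{proof}
We first show that $\chi(\Bb)$ contains $\mc[\ft]^{W_\lambda}$. The algebra $\chi(\Bb)$ contains $\mc[\Ss]$ and the functions \eqref{characterBeta}. So it contains the pull-back of $\mc[\Ss\times V_\lambda]$ under
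\[\kappa:\ft\to\Ss\times V_\lambda,\qquad t\mapsto(x(t),v_\lambda(t)).\]
Let $\mathfrak{p}$ be the parabolic subalgebra which stabilizes $\mc v_\lambda$. Let $L\supset T$ be the corresponding Levi subgroup, whose Weyl group is $W_\lambda$. Let $N^-$ be the unipotent radical of the opposite parabolic subgroup. The map $z\mapsto zv_\lambda$ is a closed embedding of $N^-$ in $V_\lambda$, because orbits of unipotent groups in affine varieties are closed. Hence
\[Y=\{(x,zv_\lambda)\,|\,x\in\Ss,\ z\in N^-,\ \Ad_z^{-1}x\in\mathfrak{p}\}\]
is closed in $\Ss\times V_\lambda$. Projecting $\Ad_z^{-1}x$ to $\fl$ defines a morphism $Y\to\fl\git L=\ft/W_\lambda$.

Write $u(t)=zz'$ with $z\in N^-$ and $z'\in U^-\cap L$. Then $v_\lambda(t)=zv_\lambda$ and $\Ad_z^{-1}x(t)=\Ad_{z'}(e+t)\in\mathfrak{p}$. So $\kappa$ takes its values in $Y$, and the composite $\ft\to Y\to\ft/W_\lambda$ is the quotient map. Every $W_\lambda$-invariant polynomial is therefore a pull-back under $\kappa$, as claimed.

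Now let $p=\chi(b)$ with $b\in\Bb$. By \eqref{character} and the equivariance of $b$,
\[
p(t)\,\langle\xi_1,g_1v_\lambda(t)\rangle=\langle b(x(t))\,g_1^{-1}\xi_1,v_\lambda(t)\rangle=\langle b(\mu_1)\xi_1,g_1v_\lambda(t)\rangle.
\]
The entries of $b(\mu_1)$ are polynomials in $\mu_1$. Hence $pE_\lambda\subset\Rr_\lambda$.
\end{proof}

\begin{teo}\label{thmGenerators}
We have $\gr\Aa_n=\Rr=\bigoplus_{\lambda\in P_+}\Gamma_\lambda^{W_\lambda}$. The algebra $\Aa_n$ is generated by the coordinates of $\mu_1,\ldots,\mu_n$ and the images of $\Phi_{\varpi_1},\ldots,\Phi_{\varpi_r}$.
\end{teo}
\begin{proof}
Propositions \ref{propLeading} and \ref{propLift} give
\[\Rr\subset\gr\Aa_n\subset\bigoplus_\lambda\Gamma_\lambda^{W_\lambda}.\]
Let $\phi\in\Gamma_\lambda$ be $W_\lambda$-invariant. By Lemma \ref{lemmaBroer} we can write $\phi=\sum_kp_k\phi_k$ with $p_k\in\mc[\ft]$ and $\phi_k\in\Rr_\lambda$. The $\phi_k$ are $W_\lambda$-invariant, so after averaging we may assume that the $p_k$ are invariant too. Then $\phi\in\Rr_\lambda$ by Lemma \ref{lemmaInvariantsStable}. This proves the equalities. The last claim follows from Proposition \ref{propLift} and Lemma \ref{lemmaFiltration}.
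\end{proof}

\begin{remark}\label{remarkPW}
{\rm It follows that $\Ff_d$ is generated over $\mc[\g^n]$ by the elements of $\Aa_n$ which lie in $C(\lambda)^{\otimes n}\otimes\mc[\Ss]$ for some $\lambda$ with $|\lambda|\leq d$. In this sense $(\Ff_d)$ is the Peter--Weyl filtration of $\Aa_n$. The sum over $\lambda$ in Theorem \ref{thmGenerators} is the coherent counterpart of the sum in the Hall--Littlewood formula for the Hilbert series \cite{GRRY,BFN2}.}
\end{remark}

\section{The geometry of $\Mm_n$}

\subsection{Singularities}
By Theorem \ref{thmFinGen}, $\Mm_n$ is a normal affine variety. For a non-empty subset $K\subset\{1,\ldots,n\}$, let $Z_K\subset\Mm_n$ be the closed set on which $\mu_i\notin\g_\reg$ for all $i\in K$.

\begin{lem}\label{lemmaCodim}
The codimension of $Z_K$ in $\Mm_n$ is at least $\#K+1$.
\end{lem}
\begin{proof}
Let $I\subset\mc[\g^n]$ be the ideal of the corresponding closed subset of $\g^n$. Its image in $\Aa_n$ lies in $\Ff_0$. By Lemma \ref{lemmaFiltration}, $\dim Z_K$ is at most the dimension of the zero set of $I$ in $\Spec\gr\Aa_n$. By Theorem \ref{thmFinGen}, this is at most the dimension of the zero set of $I$ in $\Tt$. In view of \eqref{dimT}, it is enough to bound the codimension of the zero set of $I$ in $X$.

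This set is defined by the conditions $y_i\notin\g_\reg$ for $i\in K$. It lies over the hypersurface $\ft\setminus\ft_\reg$. For a given $t$, the non-regular elements form a proper closed subset of the affine space $t+\fu$, by (K3). So each index $i\in K$ contributes at least one more to the codimension.
\end{proof}

\begin{teo}\label{thmSympl}
The singular locus of $\Mm_n$ has codimension at least $4$, and $\omega$ extends to a symplectic form on the smooth locus. Consequently $\Mm_n$ has terminal symplectic singularities.
\end{teo}
\begin{proof}
We prove the first claim by induction on $n$. For $n\leq2$ the variety is smooth, by Lemma \ref{lemmaInduction}. Let $n\geq3$. By the same lemma and the induction hypothesis, the singular locus of each open set $\mu_i^{-1}(\g_\reg)$ has codimension at least $4$. The complement of the union of these open sets is $Z_{\{1,\ldots,n\}}$. It has codimension at least $n+1\geq4$, by Lemma \ref{lemmaCodim}.

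The complement of $\Mm_n^\circ$ in $\Mm_n$ is the union of the sets $Z_{\{i\}}$, so it has codimension at least $2$. Hence $\omega$ extends to a closed $2$-form on the smooth locus. The top exterior power of this form vanishes on no divisor, so it vanishes nowhere. The last claim now follows from \S\ref{sectionSymplSing}.
\end{proof}

Adding nilpotent data at the holes amounts to cutting by Slodowy slices. The same conclusion holds for the resulting varieties.

\begin{cor}
Let $\Ss_1,\ldots,\Ss_n\subset\g$ be Slodowy slices. Then $\Mm'=\mu^{-1}(\Ss_1\times\cdots\times\Ss_n)\subset\Mm_n$ is normal and has symplectic singularities.
\end{cor}
\begin{proof}
The action maps $G\times\Ss_i\to\g$ are smooth, so by base change $G^n\times\Mm'\to\Mm_n$ is smooth. Thus $\Mm'$ is normal, its singular locus has codimension at least $4$, and its smooth locus is its intersection with that of $\Mm_n$. The preimage of a Slodowy slice under the moment map of a symplectic manifold is a symplectic submanifold, see \cite{CR}. We conclude by Flenner's theorem.
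\end{proof}

\subsection{Factoriality and grading}
\begin{prop}\label{propUFD}
The algebra $\Aa_n$ is a unique factorization domain.
\end{prop}
\begin{proof}
The ring $\mc[G^n\times\Ss]$ is factorial and its units are constant. So it is enough to show that every factor $F'$ of a non-zero element $F\in\Aa_n$ belongs to $\Aa_n$.

Consider the action of the kernel of the multiplication $T^n\to T$ on $G^n\times\ft_\reg$, as in \S\ref{sectionFiltration}. It grades the domain $\mc[G^n\times\ft_\reg]$ by the free abelian group $P^n/P$, and $F$ is homogeneous of degree $0$. Hence $F'$ is homogeneous. As in \eqref{symmetry}, its degree is fixed by $W$. Since $G$ is semisimple, this degree is $0$. So $F'$ satisfies \eqref{invariance} for semisimple $x$, and therefore for all $x$.
\end{proof}

Being factorial and terminal, $\Mm_n$ has no projective symplectic resolution unless it is smooth.

The formula $s\cdot(g,x)=(g_1h(s),\ldots,g_nh(s),s\cdot x)$ defines an action of $\mc^\times$ on $G^n\times\Ss$. It descends to $\Mm_n^\circ$, because $J_{s\cdot x}=h(s)^{-1}J_xh(s)$. So it defines a grading of $\Aa_n$.

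\begin{prop}\label{propCone}
The form $\omega$ and the moment maps have degree $2$. The image of $\Phi_\lambda$ has degree $(n-2)|\lambda|$. In particular, for $n\geq3$ the algebra $\Aa_n$ is generated by elements of positive degree.
\end{prop}
\begin{proof}
The first claim is clear from the formulas for $\omega$ and $\mu_i$. By \eqref{homogeneity} we have $\Bb_{s\cdot x}=h(s)^{-1}\Bb_xh(s)$. Evaluating both sides on $\xi_\lambda$, we deduce that
\[\beta_{s\cdot x}\bigl(h(s)^{-1}\xi\bigr)=s^{|\lambda|}\,h(s)^{-1}\beta_x(\xi)\,h(s).\]
In the definition of $\Phi_\lambda$, the $n$ operators thus contribute $s^{n|\lambda|}$. The vectors $\xi_\lambda$ and $v_\lambda^-$ contribute $s^{-|\lambda|}$ each. The last claim follows from Theorem \ref{thmGenerators}.
\end{proof}

For example, let $n=3$. For $G=SL_2$, the space $(V_{\varpi_1}^*)^{\otimes3}$ has degree $1$ and dimension $8$. For $G=SL_3$, all our generators have degree $2$, and their number is $3\cdot8+27+27=78$. This agrees with the two varieties mentioned in the introduction.

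\subsection{The Moore--Tachikawa TQFT}
We use the following result, due to Ginzburg and Kazhdan \cite{GK} and proved in \cite[\S5]{BFN2} and \cite{CM}. There is a two-dimensional TQFT with values in affine Poisson schemes with Hamiltonian actions, in which composition is Hamiltonian reduction. Its value on a sphere with $n\geq1$ holes is $\Mm_n$, where the action of $G$ at each incoming circle is twisted by $\theta$.

\begin{cor}\label{corTQFT}
The value of this TQFT on every compact oriented surface is a scheme of finite type. Its values on spheres with holes are factorial varieties with terminal symplectic singularities.
\end{cor}
\begin{proof}
The second claim is Theorem \ref{thmSympl} together with Proposition \ref{propUFD}. Every surface is obtained by gluing finitely many spheres with holes along $k$ circles, for some $k$. Its algebra of functions is therefore of the form $(A/I)^{G^k}$. Here $A$ is a tensor product of algebras $\Aa_n$, and $I$ is generated by the coordinates of the moment map of $G^k$. This algebra is finitely generated by Theorem \ref{thmFinGen} and the Hilbert--Nagata theorem.
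\end{proof}

\section{Reductive groups and the multiplicative case}\label{sectionMult}
The definitions of \S\ref{sectionDef} make sense for any connected reductive group $L$. We denote the resulting objects by $\Aa_n(L)$ and $\Mm_n(L)$.

\begin{prop}\label{propReductive}
The algebra $\Aa_n(L)$ is finitely generated, and $\Mm_n(L)$ has symplectic singularities.
\end{prop}
\begin{proof}
Write $L=(G\times Z)/C$, where $G$ is simply connected and semisimple, $Z$ is a torus and $C$ is a finite central subgroup. The centralizers in $L$ are the quotients by $C$ of the centralizers in $G\times Z$, and $\Mm_n(Z)=T^*Z$. So \eqref{invariance} gives
\[\Aa_n(L)=\bigl(\Aa_n(G)\otimes\mc[T^*Z]\bigr)^C,\]
where $C$ acts by translating $g_1$. This action preserves the symplectic form. The result follows from Theorems \ref{thmFinGen} and \ref{thmSympl}, and from \S\ref{sectionSymplSing}.
\end{proof}

Let $G$ be simply connected and semisimple again, acting on itself by conjugation. Steinberg \cite{St} constructed a section $\Sigma\subset G_\reg$ of $G\to G\git G$ such that the conjugation map $G\times\Sigma\to G_\reg$ is smooth and surjective. Let $\Aa_n^\times\subset\mc[G^n\times\Sigma]$ be the subalgebra defined by \eqref{invariance}, where $J_x$ is now the centralizer of $x\in\Sigma$. Multiplicative Moore--Tachikawa varieties of this kind are considered in \cite{BM}.

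\begin{teo}
The algebra $\Aa_n^\times$ is finitely generated, and $\Spec\Aa_n^\times$ has rational Gorenstein singularities.
\end{teo}
\begin{proof}
The formation of $\Aa_n^\times$ commutes with flat base change on $G\git G$, and both claims are local for the \'etale topology on $G\git G$. Fix a semisimple element $s\in G$. Its centralizer $L$ is connected and reductive. By Luna's slice theorem \cite{Lu}, there is an affine variety $Y$ with \'etale maps to $G\git G$ and to $\fl\git L$, the first of which covers the class of $s$, and there is a $G$-isomorphism over $Y$
\[
G\times_{G\git G}Y\;\cong\;G\times^L\bigl(\fl\times_{\fl\git L}Y\bigr).
\]
It preserves stabilizers, so it matches the regular loci.

The slice $\Sigma$ and a Kostant slice of $\fl$ give two sections of this regular locus over $Y$. The elements of $G$ which conjugate the first section to the second form a scheme which is smooth and surjective over $Y$. After a further \'etale base change we may therefore assume that the two sections are conjugate by a morphism $Y\to G$. Translating each $g_i$ by this morphism, we can compute the invariants with the second section, whose stabilizers lie in $L$. Since $\mc[G^n]=(\mc[G^n]\otimes\mc[L^n])^{L^n}$, this gives
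\[
\Aa_n^\times\otimes_{\mc[G]^G}\mc[Y]\;\cong\;\Bigl(\mc[G^n]\otimes\Aa_n(L)\otimes_{\mc[\fl]^L}\mc[Y]\Bigr)^{L^n}.
\]
The right-hand side is finitely generated, by Proposition \ref{propReductive} and the Hilbert--Nagata theorem. Its spectrum is a fiber bundle over $(G/L)^n$ whose fiber is \'etale over $\Mm_n(L)$. So it has rational Gorenstein singularities.
\end{proof}

\end{document}
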